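\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\title[Nonexistence of small global sound waves]
{Nonexistence of small global sound waves on flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}

\begin{document}

\begin{abstract}
In one space dimension, every nonconstant periodic sound wave in an isentropic polytropic gas
breaks. We ask whether further space dimensions allow some small waves to persist, and we prove that
they do not. On every flat torus of dimension $d\geq2,$ an irrotational solution of the genuinely
nonlinear isentropic Euler equations which stays close to rest in $H^{6+5d/2}$ for all positive time
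is constant. Thus there are no small time-periodic, quasi-periodic, or almost periodic sound waves,
whatever their frequencies. Quantitatively, every nonconstant solution of small energy either breaks
down or has its higher Sobolev norms exceed a negative power of the energy, within an explicit time.
No symmetry or genericity is assumed. These results follow from a general theorem, which combines
small divisor estimates, a normal form, and a Riccati inequality. The theorem also applies, on almost
every torus, to variational quasilinear wave equations which violate the first or the second null
condition. For the full Euler equations, it bounds the amplitude of a persistent small wave in terms
of the entropy gradient and the vorticity.
\end{abstract}

\maketitle

\section{Introduction}

The linear theory of sound in an enclosure is built from oscillations which last forever. When the
nonlinearity is restored, a basic question is whether any such oscillations survive. If they do,
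whether as standing waves, as quasi-periodic motions, or simply as solutions which remain small and
smooth, then they are natural candidates for the long-time behavior of the gas. If they do not, then
every acoustic disturbance, however weak, must eventually leave the regime of the linear theory.

In one space dimension the answer is classical. Lax showed that periodic solutions of genuinely
nonlinear $2\times2$ systems, such as isentropic gas dynamics, develop singularities \cite{lax}; see
\cite{chenPanZhu} for large data, and \cite{glimmLax} for the decay which follows. Klainerman and
Majda removed the assumption of genuine nonlinearity, proving for instance that the nonlinear
vibrating string has no small, smooth, nontrivial global solutions \cite{klainermanMajda}. These
theorems cover all small data, and their proofs rest on the existence of Riemann invariants. Without
that structure the conclusion can fail. Temple and Young have constructed shock-free, time-periodic
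solutions of the one-dimensional Euler equations with nonconstant entropy \cite{templeYoung}, in which
repeated interactions between waves balance the steepening.

In several dimensions there are no Riemann invariants, even at constant entropy. The theory of
singularity formation there is extensive, and we mention only
\cite{john}, \cite{sideris}, \cite{alinhac}, \cite{christodoulou}, \cite{lukSpeck}, \cite{bsv}, and
the recent work of Klainerman, Wang, Yang, and Yu on the inevitability of shocks in $\mathbb{R}^{3}$
\cite{kwyy}. These works treat either localized disturbances, whose parts separate as they propagate,
or open sets of data dominated by a single steepening wave. On a torus, waves travel in infinitely
many directions and never separate. We know of no earlier result which excludes the possibility that
their interactions sustain a small, smooth oscillation.

Weakly nonlinear geometric optics suggests that they cannot. For data equal to $\varepsilon$ times a
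fixed irrotational profile, the leading approximation on the time scale $1/\varepsilon$ is a family of
uncoupled Burgers equations, one for each lattice direction. This structure and its justification are
found in \cite{hmr}, \cite{jmr}, \cite{schochet}, \cite{masmoudi}, \cite{danchin}. It does not settle
the question, however. A sequence of time-periodic solutions tending to zero need not have a limiting
profile, since the energy may sit at higher and higher wavenumbers. There, neighboring lattice
directions are nearly resonant, and their coupling involves small divisors.

Our main result answers the question for every flat torus of dimension $d\geq2.$ Let $s_{0}=6+5d/2.$
We show in Corollary \ref{eulerCor} that an irrotational solution of the genuinely nonlinear
isentropic Euler equations which remains in a fixed small ball of $H^{s_{0}}$ for all $t\geq0$ is
constant. The same holds for smooth flows in a rectangular box with rigid walls. Theorem
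\ref{growthTheorem} is a quantitative version: for $s\geq s_{0},$ every nonconstant solution of size
$\varepsilon$ in $L^{2}$ either breaks down or satisfies
$$\|u(t)\|_{H^{s}}>c\,\varepsilon^{-(s-s_{0})/(6+3d)},$$
within a time inversely proportional to the largest Fourier coefficient of the data. These results
are proved in Section \ref{section:euler}.

They are consequences of Theorem \ref{generalTheorem}, which concerns a class of systems with
quadratic or cubic nonlinearity and is the subject of Section \ref{section:general}. In Section
\ref{section:further}, we apply it to quasilinear wave equations with a Lagrangian
$L(\partial\phi).$ If either the first or the second null condition fails, then on almost every torus
there are no nontrivial small global solutions. This covers the vibrating membrane, the
multidimensional form of the string of \cite{klainermanMajda}. In Section \ref{section:full}, we allow
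entropy variation and vorticity, and we bound the amplitude of any persistent small wave by a power of
their size. Some inhomogeneity of the medium, such as that used in \cite{templeYoung}, is therefore
necessary for small persistent sound on a torus of any dimension.

The proof draws on three known ideas. A normal form, in the sense of Shatah \cite{shatah}, reduces the
wave in each lattice direction to a scalar conservation law with a source term. The source is of
higher order in the amplitude, but the small divisors cost it several derivatives. The Riccati
argument of Lax \cite{lax} then shows that the wave can persist only if the source is large. Finally,
the loss of derivatives is absorbed by an inequality which bounds a weak norm by itself times a small
strong norm. This last device was used by Ambrose and Wright \cite{ambroseWright} to exclude small
time-periodic solutions of dispersive equations for almost every period. Here no periodicity in time
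is assumed, and no periods are excluded.

We do not prove that every solution forms a shock in finite time; our estimates stop once a high
Sobolev norm has become large. This and other limitations are taken up in Section
\ref{section:discussion}.

\section{Nonexistence of small global solutions}\label{section:general}

Let $d\geq2,$ and let $\mathbb{T}=\mathbb{R}^{d}/\Lambda$ be a flat torus, with its measure normalized
to have total mass one. We write $g=\sum_{k\in\Lambda^{*}}g_{k}e^{ik\cdot x},$ where the dual lattice
is $\Lambda^{*}=G\mathbb{Z}^{d}$ for an invertible matrix $G.$ A statement holds for almost every
torus if it holds for Lebesgue almost every $G.$ With $\langle k\rangle=(1+|k|^{2})^{1/2},$ we set
$$\|g\|_{H^{s}}^{2}=\sum_{k}\langle k\rangle^{2s}|g_{k}|^{2},\qquad
|g|_{\sigma}=\sum_{k}\langle k\rangle^{\sigma}|g_{k}|.$$

Our unknown is $u=(r,v),$ with values in $\mathbb{R}\times\mathbb{R}^{d},$ and our system is
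\begin{equation}\label{system}
\partial_{t}r+\dv(v+P(u))=f^{r},\qquad \partial_{t}v+\nabla(r+Q(u))=f^{v}.
\end{equation}
The functions $P$ and $Q$ are smooth near the origin and are $O(|u|^{n}),$ where $n=2$ or $n=3.$ The
forcing $f=(f^{r},f^{v})$ will be zero in the main application. We call a pair $(r,v)$
\emph{admissible} if $r$ has mean zero and $v$ is the gradient of a function on $\mathbb{T}.$ By a
solution on an interval $I,$ we mean an admissible $u\in C(I;H^{s})\cap C^{1}(I;H^{s-1})$ which
satisfies (\ref{system}) with an admissible $f\in C(I;H^{s-1}).$

The linear waves are indexed by the set
$$\Xi=\{\xi=(\tau,k):\ k\in\Lambda^{*}\setminus\{0\},\ \tau=\pm|k|\}.$$
The \emph{direction} of $\xi$ is the unit vector $\omega(\xi)=k/\tau;$ note that $\xi$ and $-\xi$
have the same direction. Let
$$e_{\xi}=(1,\omega(\xi)),\qquad a_{\xi}=\tfrac12\, e_{\xi}\cdot u_{k}.$$
For admissible $u,$ the vector $v_{k}$ is parallel to $k,$ and therefore
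\begin{equation}\label{expansion}
u=\sum_{\xi\in\Xi}a_{\xi}e_{\xi}e^{ik\cdot x},\qquad a_{-\xi}=\overline{a_{\xi}},\qquad
|u_{k}|^{2}=2\sum_{\tau=\pm|k|}|a_{(\tau,k)}|^{2}.
\end{equation}
In these variables, (\ref{system}) reads
\begin{equation}\label{modeEquation}
(\partial_{t}+i\tau)a_{\xi}=-\frac{i\tau}{2}\big(\omega(\xi)\cdot P(u)+Q(u)\big)_{k}
+\frac12\, e_{\xi}\cdot f_{k}.
\end{equation}
For a unit vector $\omega,$ let $\Phi_{\omega}$ be the symmetric $n$-linear form such that
$$\tfrac12(\omega\cdot P(u)+Q(u))=\Phi_{\omega}(u,\ldots,u)+O(|u|^{n+1}).$$
The self-interaction of waves with direction $\omega$ is measured by
$$\beta(\omega)=\Phi_{\omega}\big((1,\omega),\ldots,(1,\omega)\big).$$

An \emph{interaction} is a tuple $(\xi;\xi_{1},\ldots,\xi_{n})$ of elements of $\Xi$ with
$k=k_{1}+\cdots+k_{n}.$ Its divisor is
$$\Omega=\tau-\tau_{1}-\cdots-\tau_{n}.$$
We call the interaction \emph{trivial} if all of its members have the same direction, or if $n=3$ and
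$(\xi_{1},\xi_{2},\xi_{3})$ is a permutation of $(\xi,\xi',-\xi')$ for some $\xi'.$ Trivial
interactions have $\Omega=0.$ We make the following hypotheses.\\

\noindent{\bf(H)} There exist $\gamma>0,$ $\nu\geq0,$ and $\mu\geq0$ such that every nontrivial
interaction satisfies
\begin{equation}\label{h1}
|\Omega|\geq\gamma\Big(\max_{1\leq j\leq n}\langle k_{j}\rangle\Big)^{-\nu},
\end{equation}
and every $\xi=(\tau,k)\in\Xi$ satisfies
\begin{equation}\label{h2}
|\beta(\omega(\xi))|\geq\gamma\langle k\rangle^{-\mu}.
\end{equation}

We verify these conditions in Sections \ref{section:quadratic} and \ref{section:cubic}, and we draw
their consequences in the rest of the section.

\subsection{The divisor estimate: the quadratic case}\label{section:quadratic}

For three waves, no assumption on the torus is needed.

\begin{lemma}\label{quadraticLemma}
Let $n=2.$ On every flat torus, (\ref{h1}) holds with $\nu=3$ and some $\gamma>0.$
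\end{lemma}

\noindent{\bf Proof:} Let $K=\max(\langle k_{1}\rangle,\langle k_{2}\rangle).$ The number $|\Omega|$
is one of the four numbers
$$|k|+|k_{1}|+|k_{2}|,\quad |k_{1}|+|k_{2}|-|k|,\quad |k|+|k_{2}|-|k_{1}|,\quad
|k|+|k_{1}|-|k_{2}|.$$
Each is at most $4K,$ and by Heron's formula their product is $4|k_{1}\wedge k_{2}|^{2}.$ If $k_{1}$
and $k_{2}$ are not parallel, then $k_{1}\wedge k_{2}$ is the image of a nonzero integer bivector
under the invertible map induced by $G.$ Its length is bounded below, so $|\Omega|\geq cK^{-3}.$

If $k_{1}$ and $k_{2}$ are parallel, then $\Omega$ is an integer multiple of the length of a nonzero
vector of $\Lambda^{*}.$ Thus either $|\Omega|\geq c$ or $\Omega=0.$ In the latter case,
$\xi=\xi_{1}+\xi_{2},$ and each of these three vectors is a nonzero multiple of $(1,\omega(\xi))$ or
of $(1,-\omega(\xi)).$ Since these two vectors are independent, $\xi_{1}$ and $\xi_{2}$ both have
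direction $\omega(\xi),$ and the interaction is trivial. \hfill$\blacksquare$

\subsection{The divisor estimate: the cubic case}\label{section:cubic}

For four waves, we must discard a null set of tori. We use a consequence of the Remez inequality of
Brudnyi and Ganzburg \cite{brudnyiGanzburg}. If $\Pi$ is a real polynomial of degree at most $m$
having a coefficient of absolute value at least one, and if $\mathcal{B}$ is a ball, then
\begin{equation}\label{sublevel}
\operatorname{meas}\{x\in\mathcal{B}:|\Pi(x)|\leq\varepsilon\}\leq C\varepsilon^{1/m},
\qquad 0<\varepsilon\leq1,
\end{equation}
with $C$ depending only on $\mathcal{B}$ and $m.$

\begin{lemma}\label{cubicLemma}
Let $n=3.$ On almost every torus, (\ref{h1}) holds with $\nu=48d+47$ and some $\gamma>0.$
\end{lemma}

\noindent{\bf Proof:} Put $\xi_{0}=-\xi,$ so that $\sum_{i=0}^{3}k_{i}=0$ and
$\Omega=-\sum_{i=0}^{3}\tau_{i}.$ Write $k_{i}=Gj_{i}$ with $j_{i}\in\mathbb{Z}^{d}.$ An interaction
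is specified, independently of $G,$ by the $j_{i}$ and the signs of the $\tau_{i}.$ Let $J$ be the
largest absolute value of an entry of the $j_{i}.$ Choose a primitive integer vector $p_{l}$ on each
of the distinct lines spanned by the $j_{i};$ there are at most four. Collecting terms, we have
$$\Omega=\sum_{l}m_{l}|Gp_{l}|,$$
where the $m_{l}$ are integers independent of $G,$ and $|m_{l}||p_{l}|\leq CJ.$

Suppose first that every $m_{l}$ is zero. Then no line contains exactly one of the $j_{i}.$ If there
are two lines, then both the $k_{i}$ and the $\tau_{i}$ sum to zero on each line, so the $\xi_{i}$
cancel in pairs. If there is one line, then the $\xi_{i}$ are nonzero multiples of the independent
vectors $(1,\pm\omega(\xi)),$ and they sum to zero. Thus they either share one direction or cancel in
pairs. In every case the interaction is trivial.

Now suppose that some $m_{l},$ say $m_{1},$ is not zero. Consider the product over all choices of
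signs,
$$\Pi(G)=\prod_{\pm}\Big(\sum_{l}\pm m_{l}|Gp_{l}|\Big).$$
It is even in each $|Gp_{l}|,$ so it is a polynomial in the entries of $G,$ with integer coefficients
and degree at most $16.$ None of its factors vanishes identically. Indeed, at a matrix whose kernel is
exactly $\mathbb{R}p_{1},$ the function $|Gp_{1}|$ is not differentiable, while the other
$|Gp_{l}|$ are. The factors are real analytic on the dense open set where all $Gp_{l}\neq0,$ and this
set is connected because $d\geq2.$ Hence $\Pi$ is not the zero polynomial.

By (\ref{sublevel}), the set of $G$ in a fixed ball with $|\Pi(G)|\leq J^{-16(3d+2)}$ has measure at
most $CJ^{-3d-2}.$ There are at most $CJ^{3d}$ interactions with a given $J.$ We apply the
Borel--Cantelli lemma, and we also discard the zero sets of the countably many polynomials $\Pi.$ For
almost every $G,$ we obtain $c>0$ such that $|\Pi(G)|\geq cJ^{-16(3d+2)}$ for all of them. One factor
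of $\Pi$ is $\Omega,$ and there are at most $15$ others, each bounded by $CJ.$ Since
$J\leq C\max_{1\leq j\leq3}\langle k_{j}\rangle,$ the estimate follows. \hfill$\blacksquare$

The condition (\ref{h2}) holds on every torus, with $\mu=0,$ if $\beta$ has no zero on the unit
sphere. When $\beta$ does have zeros, we use the next lemma.

\begin{lemma}\label{betaLemma}
Let $n=2$ or $n=3,$ and assume that $\beta$ is not identically zero on the unit sphere. On almost
every torus, (\ref{h2}) holds with $\mu=8d+8$ and some $\gamma>0.$
\end{lemma}

\noindent{\bf Proof:} The function $\beta$ is a polynomial of degree at most four. In a stereographic
coordinate $y$ on a hemisphere, $(1+|y|^{2})^{4}\beta$ is a nonzero polynomial of degree at most
eight. By (\ref{sublevel}), the subset of the sphere where $|\beta|\leq\varepsilon$ has measure at
most $C\varepsilon^{1/8}.$ Let the entries of $G$ be independent standard Gaussians; this measure has
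the same null sets as Lebesgue measure. For $j\in\mathbb{Z}^{d}\setminus\{0\},$ the vector $Gj/|Gj|$
is uniformly distributed on the sphere. Hence $|\beta(Gj/|Gj|)|$ is almost surely nonzero, and it is
at most $|j|^{-8d-8}$ with probability at most $C|j|^{-d-1}.$ These probabilities are summable, and
the Borel--Cantelli lemma applies. \hfill$\blacksquare$

\subsection{Reformulation}\label{section:reformulation}

From now on we assume {\bf(H)}. We set
\begin{equation}\label{exponents}
D=2\mu+\nu+3+(n+1)d,\qquad s_{0}=D-\frac d2,
\end{equation}
and we fix $s\geq s_{0}.$ Constants may depend on $\Lambda,$ on $s,$ on the constants in {\bf(H)}, and
on bounds for finitely many derivatives of $P$ and $Q$ on a fixed ball. They do not depend on the
solution, on the direction $\omega,$ or on the parameter $N$ introduced next.

For $N\geq1,$ we define norms adapted to the wavenumber $N$:
$$\|g\|_{(N)}=N^{d/2}\big(\|g\|_{L^{2}}+N^{-s}\|g\|_{H^{s}}\big),\qquad
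[g]_{N}=\sum_{k}\Big(1+\frac{\langle k\rangle}{N}\Big)^{\nu+2}|g_{k}|.$$
We have $s>\nu+3+d/2.$ Splitting the sum at $\langle k\rangle=N$ and using the Cauchy--Schwarz
inequality, we find
\begin{equation}\label{wiener}
|g|_{\sigma}\leq CN^{\sigma}\|g\|_{(N)},\qquad 0\leq\sigma\leq\nu+3.
\end{equation}
It follows that
\begin{equation}\label{bracket}
\|g\|_{L^{\infty}}\leq[g]_{N}\leq C\|g\|_{(N)},\qquad [\nabla g]_{N}\leq CN\|g\|_{(N)}.
\end{equation}
The norm $[\,\cdot\,]_{N}$ is submultiplicative, since its weight is.

We also use the Moser estimates \cite[Chapter 13]{taylor}. These state that
$$\|g\tilde g\|_{H^{s}}\leq C\big(\|g\|_{L^{\infty}}\|\tilde g\|_{H^{s}}
+\|g\|_{H^{s}}\|\tilde g\|_{L^{\infty}}\big),\qquad \|F(g)\|_{H^{s}}\leq C\|g\|_{H^{s}},$$
the second for smooth $F$ with $F(0)=0$ and for $g$ small in $L^{\infty}.$ The same inequalities hold
with $L^{2}$ in place of $H^{s}.$ By (\ref{bracket}), if $F$ is smooth and vanishes to order $j\geq1$
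at the origin, and if $\|g\|_{(N)}$ is small, then
\begin{equation}\label{moser}
\|F(g)\|_{(N)}\leq C\|g\|_{(N)}^{j}.
\end{equation}

For each direction $\omega$ which occurs in $\Xi,$ the profile of the wave in that direction is
$$U_{\omega}(t,\theta)=\sum_{\omega(\xi)=\omega}a_{\xi}(t)e^{i\tau\theta},\qquad\theta\in\mathbb{R}.$$
Here $\tau$ runs over the nonzero integer multiples of $|k_{\omega}|,$ where $k_{\omega}$ is a
shortest nonzero vector of $\Lambda^{*}$ parallel to $\omega.$ Thus $U_{\omega}$ is real, has mean
zero, and has period $2\pi/|k_{\omega}|.$ All of these periods are at most
$$\ell_{0}=2\pi\Big/\min_{k\in\Lambda^{*}\setminus\{0\}}|k|.$$

\begin{lemma}\label{normalFormLemma}
There exists $c_{1}\in(0,1]$ with the following property. Let $u$ be a solution on $I,$ let $N\geq1,$
and assume that throughout $I,$
$$\|u\|_{(N)}\leq X,\qquad [f]_{N}\leq Y,\qquad N^{\nu+1}X\leq c_{1}.$$
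For each direction $\omega,$ there is a real function $W\in C(I;C^{2})\cap C^{1}(I;C^{1}),$ with mean
zero and with the same period as $U_{\omega},$ such that
\begin{equation}\label{scalarLaw}
W_{t}+\alpha(t)W_{\theta}+\beta(\omega)(W^{n})_{\theta}=R.
\end{equation}
Here $\alpha$ is real and continuous, and at each time,
$$\|W-U_{\omega}\|_{L^{\infty}}\leq CN^{\nu+1}X^{n},\qquad
\|R\|_{C^{1}}\leq C\big(N^{\nu+3}X^{n+1}+NY\big).$$
\end{lemma}

\noindent{\bf Proof:} Let $y_{\xi}$ denote the right-hand side of (\ref{modeEquation}). From
(\ref{wiener}) and (\ref{moser}), we have
\begin{align}
\sum_{\xi}\langle k\rangle^{\sigma}|a_{\xi}|&\leq CN^{\sigma}X, &&0\leq\sigma\leq\nu+3,
\label{aBound}\\
\sum_{\xi}\langle k\rangle^{\sigma}|y_{\xi}|&\leq CN^{\sigma}(NX^{n}+Y), &&0\leq\sigma\leq\nu+2.
\label{yBound}
\end{align}
For an interaction, we abbreviate $\Phi=\Phi_{\omega(\xi)}(e_{\xi_{1}},\ldots,e_{\xi_{n}});$ these
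numbers are real and uniformly bounded. Expanding $P$ and $Q$ and using (\ref{expansion}), we obtain
\begin{equation}\label{expandedMode}
(\partial_{t}+i\tau)a_{\xi}=-i\tau\sum\Phi\,a_{\xi_{1}}\cdots a_{\xi_{n}}+g_{\xi},
\end{equation}
where the sum is over all interactions with first member $\xi.$ The term $g_{\xi}$ contains the
Taylor remainders and the forcing, so that
\begin{equation}\label{gBound}
\sum_{\xi}\langle k\rangle|g_{\xi}|\leq C(N^{2}X^{n+1}+NY).
\end{equation}

We remove the nontrivial interactions. With a prime denoting the sum over these only, let
$$b_{\xi}={\sum}'\,\frac{\tau}{\Omega}\,\Phi\,a_{\xi_{1}}\cdots a_{\xi_{n}},\qquad
\tilde g_{\xi}={\sum}'\,\frac{\tau}{\Omega}\,\Phi\sum_{j=1}^{n}y_{\xi_{j}}\prod_{l\neq j}a_{\xi_{l}}.$$
Then $b_{-\xi}=\overline{b_{\xi}},$ and the product rule gives
\begin{equation}\label{bEquation}
(\partial_{t}+i\tau)b_{\xi}=i\tau\,{\sum}'\,\Phi\,a_{\xi_{1}}\cdots a_{\xi_{n}}+\tilde g_{\xi}.
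\end{equation}
By (\ref{h1}), we have
$\langle k\rangle^{\sigma}|\tau/\Omega|\leq C\sum_{j}\langle k_{j}\rangle^{\nu+1+\sigma}$ for
$0\leq\sigma\leq2.$ Therefore (\ref{aBound}) and (\ref{yBound}) yield
\begin{align}
\sum_{\xi}\langle k\rangle^{\sigma}|b_{\xi}|&\leq CN^{\nu+1+\sigma}X^{n},\qquad 0\leq\sigma\leq2,
\label{bBound}\\
\sum_{\xi}\langle k\rangle|\tilde g_{\xi}|&\leq CN^{\nu+2}X^{n-1}(NX^{n}+Y)
\leq C(N^{\nu+3}X^{n+1}+NY).\label{gTildeBound}
\end{align}
The last step uses $X\leq1$ and $N^{\nu+1}X^{n-1}\leq1.$

Next we compute the contribution of the trivial interactions. Fix $\omega,$ write $U=U_{\omega},$ and
let $\omega(\xi)=\omega.$ The interactions whose members all have direction $\omega$ contribute to the
sum in (\ref{expandedMode}) the coefficient of $e^{i\tau\theta}$ in $\beta(\omega)U^{n}.$ When $n=3,$
the remaining trivial interactions are the permutations of $(\xi,\xi',-\xi')$ with
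$\omega(\xi')\neq\omega.$ They contribute $m(t)a_{\xi},$ where
$$m(t)=3\sum_{\omega(\xi')\neq\omega}\Phi_{\omega}\big((1,\omega),e_{\xi'},e_{\xi'}\big)|a_{\xi'}|^{2}.$$
This number is real, is at most $CX^{2}$ in absolute value, and is the same for all $\xi$ with
direction $\omega.$ When $n=2,$ we set $m=0.$

Now define
$$B=\sum_{\omega(\xi)=\omega}b_{\xi}e^{i\tau\theta},\qquad
\Gamma=\sum_{\omega(\xi)=\omega}(g_{\xi}+\tilde g_{\xi})e^{i\tau\theta},\qquad W=U+B.$$
Adding (\ref{expandedMode}) and (\ref{bEquation}), we find
\begin{equation}\label{firstW}
W_{t}+W_{\theta}+\big(\beta(\omega)U^{n}+mU\big)_{\theta}=\Gamma.
\end{equation}
This is (\ref{scalarLaw}), with $\alpha=1+m$ and
$$R=\Gamma+mB_{\theta}+\beta(\omega)(W^{n}-U^{n})_{\theta}.$$
For $\sigma=0,1,2,$ the bounds (\ref{aBound}) and (\ref{bBound}) give
$$\|B\|_{C^{\sigma}}\leq CN^{\nu+1+\sigma}X^{n},\qquad
\|U\|_{C^{\sigma}}+\|W\|_{C^{\sigma}}\leq CN^{\sigma}X.$$
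Since $W^{n}-U^{n}$ is $B$ times a homogeneous polynomial of degree $n-1$ in $U$ and $W,$ its $C^{2}$
norm is at most $CN^{\nu+3}X^{n+1}.$ The same is true of $mB.$ Together with (\ref{gBound}) and
(\ref{gTildeBound}), this proves the estimate for $R.$

The same multilinear bounds show that $U$ and $B$ are continuous in time with values in $C^{2},$ that
$\Gamma$ is continuous with values in $C^{1},$ and that $m$ is continuous. The regularity of $W$ then
follows from (\ref{firstW}). \hfill$\blacksquare$

\subsection{Estimates}\label{section:estimates}

A solution of (\ref{scalarLaw}) cannot remain smooth for long unless the source is large. The
following lemma is the argument of \cite{lax}, with a source term included.

\begin{lemma}\label{riccatiLemma}
There exists $C_{1},$ depending only on $\ell_{0},$ with the following property. Let
$W\in C([0,T];C^{2})\cap C^{1}([0,T];C^{1})$ be a real solution of (\ref{scalarLaw}), with mean zero
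and with period at most $\ell_{0}.$ Assume that $\beta=\beta(\omega)\neq0$ and that
$A=\|W(0,\cdot)\|_{L^{\infty}}>0.$ If $\|R\|_{C^{1}}\leq|\beta|A^{n}/C_{1}$ on $[0,T],$ then
$$T<\frac{C_{1}}{|\beta|A^{n-1}}.$$
\end{lemma}

\noindent{\bf Proof:} Let $A_{1}=A/(2\ell_{0}),$ $K=|\beta|(A/4)^{n-2},$ and $T_{1}=1/(KA_{1}).$ If
$C_{1}$ is large enough, then $T_{1}\leq C_{1}/(|\beta|A^{n-1}),$ and the hypothesis on $R$ implies
\begin{equation}\label{smallSource}
T_{1}|R|\leq A/4,\qquad |R_{\theta}|\leq KA_{1}^{2}.
\end{equation}
We suppose that $T\geq T_{1}$ and seek a contradiction.

At time zero, take a point where $|W|=A,$ and take the largest interval around it on which
$|W|\geq A/2.$ Since $W$ has mean zero, this interval has length at most $\ell_{0}.$ The function $W$
has one sign on it, and $|W|=A/2$ at its endpoints. By the mean value theorem, the interval contains
a point where $W_{\theta}\geq A_{1}$ and a point where $W_{\theta}\leq-A_{1}.$ At one of these two
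points, $\beta W^{n-2}W_{\theta}<0.$

Follow the characteristic $\dot\theta=\alpha(t)+n\beta W^{n-1}$ from that point. Along it,
$$\frac{d}{dt}W=R,\qquad \frac{d}{dt}W_{\theta}=-n(n-1)\beta W^{n-2}W_{\theta}^{2}+R_{\theta}.$$
By (\ref{smallSource}), $W$ keeps its sign and satisfies $|W|\geq A/4$ on $[0,T_{1}].$ As long as
$|W_{\theta}|\geq A_{1},$ we therefore have
$$\frac{d}{dt}|W_{\theta}|\geq2KW_{\theta}^{2}-KA_{1}^{2}\geq KW_{\theta}^{2}.$$
Thus $|W_{\theta}|\geq A_{1}$ persists, and $|W_{\theta}|$ becomes infinite no later than $T_{1}.$
This contradicts the regularity of $W.$ \hfill$\blacksquare$

We apply the lemma in the direction of the largest Fourier coefficient of $u.$ The weak norm which we
follow in time is the continuous function
$$Z(t)=\max_{k}|u_{k}(t)|.$$

\begin{proposition}\label{doublingProp}
There exist $c_{0}\in(0,1]$ and $C_{0}>0$ with the following property. Let $u$ be a solution on
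$[t_{0},t_{0}+T],$ with $z=Z(t_{0})>0.$ Assume that $Z\leq2z$ and $\|u\|_{H^{s}}\leq M$ on this
interval, and define $N\geq1$ by $M=zN^{s+d/2}.$ Then on this interval,
\begin{equation}\label{sizeBounds}
\|u\|_{L^{2}}\leq C_{0}zN^{d/2},\qquad \|u\|_{(N)}\leq C_{0}zN^{d}.
\end{equation}
If in addition $zN^{D}\leq c_{0},$ and $[f]_{N}\leq c_{0}N^{-2\mu-1}z^{n}$ on the interval, then
$$T<C_{0}N^{2\mu}z^{1-n}.$$
\end{proposition}

\noindent{\bf Proof:} There are at most $CN^{d}$ wavenumbers with $\langle k\rangle\leq N,$ and they
contribute at most $CzN^{d/2}$ to the $L^{2}$ norm. The other wavenumbers contribute at most
$N^{-s}M=zN^{d/2}.$ This proves (\ref{sizeBounds}).

Choose $k$ with $|u_{k}(t_{0})|=z.$ Then $\langle k\rangle^{s}\leq M/z\leq N^{2s},$ so
$\langle k\rangle\leq N^{2}.$ By (\ref{expansion}), one of the two elements $\xi=(\pm|k|,k)$ has
$|a_{\xi}(t_{0})|\geq z/2.$ Let $\omega$ be its direction. Using (\ref{h2}), we have
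$$\|U_{\omega}(t_{0})\|_{L^{\infty}}\geq z/2,\qquad |\beta(\omega)|\geq\gamma N^{-2\mu}.$$

We use Lemma \ref{normalFormLemma} with $X=CzN^{d}$ and $Y=c_{0}N^{-2\mu-1}z^{n}.$ This is permitted
for small $c_{0},$ because $N^{\nu+1}X\leq CzN^{D}\leq Cc_{0}.$ Since $z\leq1,$ the lemma and the
definition of $D$ give
\begin{align*}
\|W-U_{\omega}\|_{L^{\infty}}&\leq Cz^{n}N^{\nu+1+nd}\leq Cc_{0}z,\\
\|R\|_{C^{1}}&\leq C\big(z^{n+1}N^{\nu+3+(n+1)d}+c_{0}N^{-2\mu}z^{n}\big)\leq Cc_{0}N^{-2\mu}z^{n}.
\end{align*}
If $c_{0}$ is small, then $A=\|W(t_{0})\|_{L^{\infty}}\geq z/4$ and
$\|R\|_{C^{1}}\leq|\beta(\omega)|A^{n}/C_{1}.$ Lemma \ref{riccatiLemma} now gives the bound for $T.$
\hfill$\blacksquare$

\subsection{The general theorem}\label{section:generalTheorem}

The theorem has two parts. The first says that without forcing, every nonzero solution leaves a fixed
ball. The second says how large a force must be in order to hold a nonzero solution inside that ball;
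we will use it to treat equations which are perturbations of (\ref{system}).

\begin{theorem}\label{generalTheorem}
Assume {\bf(H)}, and let $s\geq s_{0}.$ There exist $\delta>0$ and $C>0$ such that the following hold.

(a) Let $u$ be a solution on $[0,T]$ with $f=0,$ with $\|u\|_{H^{s}}\leq\delta$ throughout, and with
$z_{0}=Z(0)>0.$ Then
$$T\leq Cz_{0}^{1-n-2\mu/(s+d/2)}.$$
In particular, if $f=0$ and $\|u(t)\|_{H^{s}}\leq\delta$ for all $t\geq0,$ then $u=0.$

(b) Let $u$ be a solution on $[0,\infty),$ not identically zero, with
$\|u\|_{H^{s}}\leq M\leq\delta$ throughout. Then there exist $z>0$ and $N\geq1$ with
$M=zN^{s+d/2},$ such that (\ref{sizeBounds}) holds for all $t\geq0,$ and
\begin{equation}\label{largeForce}
\sup_{t\geq0}\,[f]_{N}>c_{0}N^{-2\mu-1}z^{n}.
\end{equation}
\end{theorem}

\noindent{\bf Proof:} We take $\delta=c_{0}.$ Since $D\leq s+d/2,$ the condition $zN^{D}\leq c_{0}$ of
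Proposition \ref{doublingProp} holds whenever $M\leq\delta.$

For (a), let $t_{j}$ be the first time at which $Z=z_{j}:=2^{j}z_{0}.$ Finitely many such times
exist, and they divide $[0,T]$ into intervals. On the interval beginning at $t_{j},$ we have
$Z\leq2z_{j}.$ By Proposition \ref{doublingProp} with $M=\delta,$ its length is less than
$C_{0}N_{0}^{2\mu}z_{j}^{1-n},$ where $N_{0}^{s+d/2}=\delta/z_{0}.$ Summing over $j$ gives the bound
for $T.$ If a global solution in the ball were nonzero at some time, we could apply this bound
starting from that time, which is impossible.

For (b), choose $t_{0}$ such that $z=Z(t_{0})\geq\frac12\sup_{t\geq0}Z(t).$ The proof of
(\ref{sizeBounds}) applies at every $t\geq0.$ If (\ref{largeForce}) failed, then Proposition
\ref{doublingProp} would bound the length of every interval $[t_{0},t_{0}+T].$ \hfill$\blacksquare$

\section{Application to the isentropic Euler equations}\label{section:euler}

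We now consider a gas with density $\rho,$ velocity $V,$ and smooth pressure law $p(\rho)$:
\begin{equation}\label{euler}
\partial_{t}\rho+\dv(\rho V)=0,\qquad
\partial_{t}V+V\cdot\nabla V+\frac{\nabla p(\rho)}{\rho}=0,\qquad \curl V=0.
\end{equation}
We work near a density $\rho_{*}>0$ at which the system is hyperbolic and genuinely nonlinear:
\begin{equation}\label{gnl}
p'(\rho_{*})>0,\qquad \rho_{*}p''(\rho_{*})+2p'(\rho_{*})\neq0.
\end{equation}
This includes polytropic and isothermal gases, as well as the shallow water equations.

\subsection{Existence theory}\label{section:existence}

The system is symmetrizable hyperbolic where $\rho>0$ and $p'(\rho)>0.$ For $s>d/2+1,$ data in
$H^{s}$ with values in this region therefore have a unique maximal solution in
$C([0,T^{*});H^{s})\cap C^{1}([0,T^{*});H^{s-1}),$ and irrotational data give irrotational solutions
\cite{majda}.

For irrotational flow the velocity equation is in conservation form, so the means $\bar\rho$ and
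$\bar V$ are both constant in time. We assume that $\bar\rho$ is close to $\rho_{*}.$ By a Galilean
transformation and a choice of the units of mass and time, we arrange that
$$\bar V=0,\qquad\bar\rho=1,\qquad p'(1)=1.$$
Neither step changes the torus. Let $h$ be the enthalpy, with $h'=p'/\rho$ and $h(1)=0.$ Then
$u=(r,v)=(\rho-1,V)$ is admissible, and it solves (\ref{system}) with $f=0,$ $n=2,$ and
\begin{equation}\label{eulerPQ}
P(u)=rv,\qquad Q(u)=\tfrac12|v|^{2}+h(1+r)-r.
\end{equation}

The energy
$$\int_{\mathbb{T}}\Big(\tfrac12(1+r)|v|^{2}+\int_{0}^{r}h(1+y)\,dy\Big)dx$$
is conserved, and its density is $\frac12|u|^{2}+O(|u|^{3}).$ Hence there is $c_{2}>0$ such that
\begin{equation}\label{energy}
\|u(t)\|_{L^{2}}\leq2\|u(0)\|_{L^{2}}\quad\text{if}\quad
\|u(0)\|_{L^{\infty}}\leq c_{2}\ \text{ and }\ \|u(t)\|_{L^{\infty}}\leq c_{2}.
\end{equation}

\subsection{Completion of the example}

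Since $h''(1)=p''(1)-1,$ we find from (\ref{eulerPQ}) that for every unit vector $\omega,$
$$\beta(\omega)=\frac12\Big(1+\frac12+\frac{h''(1)}{2}\Big)=\frac{p''(1)+2}{4}.$$
This is nonzero by (\ref{gnl}). In view of Lemma \ref{quadraticLemma}, the hypotheses {\bf(H)} hold on
every torus, with $\nu=3$ and $\mu=0.$ Thus
$$D=6+3d,\qquad s_{0}=6+\frac{5d}{2}.$$
The lower bound for $|\beta|$ and the bounds for the derivatives of $Q$ are uniform for $\bar\rho$
near $\rho_{*},$ so all of the constants of Section \ref{section:general} are uniform as well.
Conservation of energy allows us to follow a solution well beyond the ball of Theorem
\ref{generalTheorem}.

\begin{theorem}\label{growthTheorem}
Let $\mathbb{T}$ be any flat torus, and assume (\ref{gnl}). Let $s\geq s_{0}=6+5d/2,$ and let
$\kappa=(s-s_{0})/(6+3d).$ There exist $c>0$ and $C>0$ with the following property. Consider any
nonconstant $H^{s}$ solution of (\ref{euler}) with mean density close to $\rho_{*},$ normalized as
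above, and let
$$\varepsilon=\|u(0)\|_{L^{2}},\qquad z_{0}=\max_{k}|u_{k}(0)|.$$
Then either $T^{*}\leq C/z_{0},$ or there is a time $t\leq C/z_{0}$ at which
$$\|u(t)\|_{H^{s}}>c\,\varepsilon^{-\kappa}.$$
\end{theorem}

\noindent{\bf Proof:} Let $M=c\varepsilon^{-\kappa},$ and suppose that the solution exists and
satisfies $\|u\|_{H^{s}}\leq M$ on $[0,T].$ Define $z_{j}$ and $t_{j}$ as in the proof of Theorem
\ref{generalTheorem}, and define $N_{j}$ by $M=z_{j}N_{j}^{s+d/2}.$

We claim that $z_{j}\leq2\varepsilon$ whenever $t_{j}$ exists. This is clear for $j=0;$ assume it for
all indices up to $j.$ Since $s+d/2=(1+\kappa)D,$ we have
$$(z_{j}N_{j}^{D})^{1+\kappa}=z_{j}^{\kappa}M\leq2^{\kappa}c.$$
If $c$ is small, it follows that $z_{j}N_{j}^{D}\leq c_{0}.$ By (\ref{bracket}) and
(\ref{sizeBounds}), it also follows that $\|u\|_{L^{\infty}}\leq Cz_{j}N_{j}^{d}\leq c_{2}$ on the
interval beginning at $t_{j},$ and likewise at time zero. If $t_{j+1}$ exists, then (\ref{energy})
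gives $z_{j+1}\leq\|u(t_{j+1})\|_{L^{2}}\leq2\varepsilon.$ This proves the claim.

Proposition \ref{doublingProp} thus applies on each of the intervals, and we conclude that
$T<\sum_{j}C_{0}/z_{j}\leq2C_{0}/z_{0}.$ \hfill$\blacksquare$

\begin{remark}
For data equal to $\varepsilon$ times a fixed profile, the time in Theorem \ref{growthTheorem} is
$O(1/\varepsilon).$ This order cannot be improved, since the usual energy estimate keeps such a
solution of size $O(\varepsilon)$ in $H^{s}$ for a time $c/\varepsilon.$ For general data,
(\ref{sizeBounds}) at time zero gives
$1/z_{0}\leq C\varepsilon^{-1}(\|u(0)\|_{H^{s}}/\varepsilon)^{d/(2s)}.$
\end{remark}

We can now state the nonexistence result in the original variables.

\begin{cor}\label{eulerCor}
Let $\mathbb{T}$ be any flat torus of dimension $d\geq2,$ assume (\ref{gnl}), and let
$s\geq6+5d/2.$ There exists $\delta>0$ such that every solution of (\ref{euler}) on
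$[0,\infty)\times\mathbb{T}$ with
\begin{equation}\label{staysSmall}
\sup_{t\geq0}\|(\rho-\rho_{*},V)\|_{H^{s}}\leq\delta
\end{equation}
is constant. In particular, no nonconstant solution satisfying (\ref{staysSmall}) is periodic,
quasi-periodic, or almost periodic in time.

For integer $s,$ the same is true in any rectangular box, for solutions which are $C^{\infty}$ up to
the boundary and whose normal velocity vanishes there.
\end{cor}

\noindent{\bf Proof:} On the torus, (\ref{staysSmall}) implies that $\bar\rho$ is close to $\rho_{*}$
and that the normalized solution satisfies $\|u\|_{H^{s}}\leq C\delta.$ Theorem
\ref{generalTheorem}(a) gives $u=0.$

In a box, write $V=\nabla\phi,$ with $\phi$ chosen so that $\phi_{t}+\frac12|\nabla\phi|^{2}+h(\rho)=0.$
This expresses $\rho$ in terms of $\phi,$ and the mass equation becomes
$$\phi_{tt}+2\nabla\phi\cdot\nabla\phi_{t}+\sum_{i,j}\phi_{x_{i}}\phi_{x_{j}}\phi_{x_{i}x_{j}}
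-p'(\rho)\Delta\phi=0.$$
On a face, say $x_{1}=0,$ we have $\phi_{x_{1}}=0,$ so the coefficient of $\phi_{x_{1}x_{1}}$ is
$-p'(\rho)\neq0.$ The equation therefore determines the Taylor series of $\phi$ in $x_{1}$ from the
values of $\phi$ on the face. Since the equation is invariant under $x_{1}\mapsto-x_{1},$ this series
is even. Even reflection of $\phi$ across the faces thus produces a smooth solution on the torus whose
sides are twice those of the box, and the first part applies. \hfill$\blacksquare$

\section{Further examples: quasilinear wave equations}\label{section:further}

For $\zeta=(\zeta_{0},\zeta')\in\mathbb{R}\times\mathbb{R}^{d},$ let
$q(\zeta)=\zeta_{0}^{2}-|\zeta'|^{2}.$ Consider a smooth Lagrangian
$$L(\zeta)=\tfrac12q(\zeta)+L_{3}(\zeta)+L_{4}(\zeta)+O(|\zeta|^{5}),$$
where $L_{j}$ is a homogeneous polynomial of degree $j.$ With $\partial\phi=(\phi_{t},\nabla\phi),$
the Euler--Lagrange equation for a function $\phi$ on $[0,\infty)\times\mathbb{T}$ is
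\begin{equation}\label{wave}
\partial_{t}\big(L_{\zeta_{0}}(\partial\phi)\big)+\dv\big(L_{\zeta'}(\partial\phi)\big)=0.
\end{equation}
For this equation, the first and second null conditions (see \cite{alinhac}) say that $L_{3}$ and
$L_{4},$ respectively, vanish on the cone $q=0.$ The integral of $L_{\zeta_{0}}(\partial\phi)$ is
conserved and plays the role of the mean density. We fix the background state by requiring
\begin{equation}\label{charge}
\int_{\mathbb{T}}L_{\zeta_{0}}(\partial\phi)\,dx=0.
\end{equation}
Throughout this section, $s$ is a sufficiently large integer depending only on $d.$ We assume that
$\phi\in C^{s+1},$ and that its space-time derivatives satisfy
\begin{equation}\label{waveSmall}
|\partial^{j}\phi|\leq\delta\quad\text{on }[0,\infty)\times\mathbb{T},\qquad1\leq j\leq s+1.
\end{equation}

\subsection{Failure of the first null condition}\label{section:firstNull}

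Let $r=-L_{\zeta_{0}}(\partial\phi)$ and $v=\nabla\phi.$ Near the origin, $\partial\phi$ is a smooth
function of $u=(r,v).$ Then (\ref{wave}) takes the form (\ref{system}), with $f=0$ and
$$v+P(u)=-L_{\zeta'}(\partial\phi),\qquad r+Q(u)=-\phi_{t}.$$
If $L=\frac12q+L_{n+1}+O(|\zeta|^{n+2}),$ then the terms of degree $n$ in $P$ and $Q$ are
$-\partial_{\zeta'}L_{n+1}$ and $\partial_{\zeta_{0}}L_{n+1},$ evaluated at $\zeta=(-r,v).$ Euler's
identity for homogeneous functions gives
\begin{equation}\label{waveBeta}
\beta(\omega)=-\frac{n+1}{2}\,L_{n+1}(-1,\omega).
\end{equation}

Suppose that the first null condition fails. We take $n=2;$ by (\ref{waveBeta}), $\beta$ is not
identically zero on the sphere. Lemmas \ref{quadraticLemma} and \ref{betaLemma} give {\bf(H)} on
almost every torus, with $s_{0}$ depending only on $d.$ The pair $u$ is admissible by (\ref{charge}).
For small $\delta,$ Theorem \ref{generalTheorem}(a) shows that $u=0,$ so $\phi$ is constant.

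\subsection{Failure of the second null condition}

Now suppose that the first null condition holds and the second fails. We first remove $L_{3}$ by a
change of coordinates. Divide $L_{3}$ by $q,$ as polynomials in $\zeta_{0}.$ The remainder is affine
in $\zeta_{0}$ and vanishes at $\zeta_{0}=\pm|\zeta'|,$ so it is zero. Thus, for some
$\lambda\in\mathbb{R}^{1+d},$
$$L_{3}(\zeta)=-\tfrac12(\lambda\cdot\zeta)q(\zeta).$$
We introduce
$$y=(y_{0},y')=(t,x)+\lambda\phi(t,x),\qquad\psi(y)=\phi(t,x).$$
If $\phi$ is extended evenly to $t<0,$ then this map differs from the identity by a map with small
Lipschitz constant, so it is a bijection. It commutes with translations by $\Lambda.$ Hence there is
$t_{1}$ such that the region $y_{0}\geq t_{1}$ comes from the region $t>0,$ and there $\psi$ is
periodic in $y'$ and satisfies (\ref{waveSmall}) with $C\delta$ in place of $\delta.$

We have $\partial\phi=\partial\psi/(1-\lambda\cdot\partial\psi)$ and
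$dt\,dx=(1-\lambda\cdot\partial\psi)\,dy.$ Compactly supported variations of $\psi$ correspond to
compactly supported variations of $\phi.$ Therefore $\psi$ solves the Euler--Lagrange equation for
$$\tilde L(\zeta)=(1-\lambda\cdot\zeta)\,L\Big(\frac{\zeta}{1-\lambda\cdot\zeta}\Big)
=\tfrac12q+L_{4}-\tfrac12(\lambda\cdot\zeta)^{2}q+O(|\zeta|^{5}).$$
This Lagrangian has no cubic term, and its quartic term agrees with $L_{4}$ on the cone. We define $P$
and $Q$ from $\tilde L$ as in Section \ref{section:firstNull}, now with $n=3.$ By (\ref{waveBeta}) and
Lemmas \ref{cubicLemma} and \ref{betaLemma}, the hypotheses {\bf(H)} hold on almost every torus.

The mean $\bar r$ of $r=-\tilde L_{\zeta_{0}}(\partial\psi)$ is constant, but it need not be zero. Let
$$u=(r-\bar r,\nabla\psi),\qquad\bar u=(\bar r,0).$$
By (\ref{wave}) and (\ref{charge}), the vector field $L_{\zeta}(\partial\phi)$ has zero flux through
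each hypersurface $y_{0}=\mathrm{const}.$ In the coordinates $y',$ the density of this flux is
$\partial_{y_{0}}\psi+O(|\partial\psi|^{2}).$ It follows that
$|\bar r|\leq C\|\partial\psi\|_{L^{2}}^{2}\leq C(\|u\|_{L^{2}}^{2}+\bar r^{2}).$ Since $\bar r$ is
small, at every time we have
\begin{equation}\label{meanBound}
|\bar r|\leq C\|u\|_{L^{2}}^{2}.
\end{equation}
The pair $u$ is admissible, and it solves (\ref{system}) with
$$f=-\Big(\dv\big(P(u+\bar u)-P(u)\big),\ \nabla\big(Q(u+\bar u)-Q(u)\big)\Big).$$

Suppose that $u$ is not identically zero. Take $z$ and $N$ from Theorem \ref{generalTheorem}(b), with
$M=C\delta$ and with time measured from $t_{1}.$ The two differences in the formula for $f$ are
$\bar r$ times smooth functions of $(u,\bar r)$ which vanish to second order. By (\ref{meanBound}),
$\|\bar u\|_{(N)}\leq C\|u\|_{(N)}.$ Using (\ref{bracket}), (\ref{moser}), and (\ref{sizeBounds}), we
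obtain
$$[f]_{N}\leq CN|\bar r|\,\|u\|_{(N)}^{2}\leq CN\|u\|_{(N)}^{4}\leq Cz^{4}N^{4d+1}.$$
Comparison with (\ref{largeForce}) gives $c_{0}<CzN^{2\mu+2+4d}\leq CzN^{D}\leq C\delta,$ which is
false for small $\delta.$ Thus $u=0,$ and then $\bar r=0$ by (\ref{meanBound}). So $\phi$ is constant
for large $t,$ and by uniqueness for the hyperbolic equation (\ref{wave}), it is constant for all
$t\geq0.$ Combining the two cases, we have the following result.

\begin{cor}\label{waveCor}
For each $d\geq2,$ there is an integer $s$ with the following property. Let $L$ violate the first or
the second null condition. For almost every torus of dimension $d,$ there exists $\delta>0$ such that
every solution of (\ref{wave}) satisfying (\ref{charge}) and (\ref{waveSmall}) is constant.
\end{cor}

The corollary applies, for instance, to the vibrating membrane
$$\phi_{tt}=\dv\Big(\frac{\nabla\phi}{\sqrt{1+|\nabla\phi|^{2}}}\Big),$$
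for which $L_{3}=0$ and $L_{4}=|\zeta'|^{4}/8.$

\begin{remark}
Some tori must be excluded in Corollary \ref{waveCor}. If $L=\frac12q+\zeta_{1}^{3},$ then on the
square torus every periodic function $\phi=g(x_{2}-t)$ satisfies (\ref{wave}) and (\ref{charge}). Some
condition on $L$ is needed as well. For $L=1-\sqrt{1-q},$ which satisfies both null conditions, the
plane waves $\phi=g(k\cdot x-|k|t),$ with $g$ $2\pi$-periodic and $k\in\Lambda^{*},$ are global
solutions on every torus.
\end{remark}

\section{The full Euler equations}\label{section:full}

We now admit vorticity and a variable entropy $S,$ with a smooth pressure law $p(\rho,S)$:
\begin{equation}\label{fullEuler}
\partial_{t}\rho+\dv(\rho V)=0,\quad
\partial_{t}V+V\cdot\nabla V+\frac{\nabla p}{\rho}=0,\quad
\partial_{t}S+V\cdot\nabla S=0.
\end{equation}
This system has nonconstant small global solutions, such as steady shear flows. We show that no small
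global solution can be much larger than its entropy gradient and vorticity.

\begin{cor}\label{fullCor}
Let $\mathbb{T}$ be any flat torus of dimension $d\geq2,$ and let $s\geq6+5d/2.$ Assume that
$p(\cdot,S_{*})$ satisfies (\ref{gnl}). There exist $\delta_{1}>0$ and $C>0$ with the following
property. Let $(\rho,V,S)\in C([0,\infty);H^{s})$ solve (\ref{fullEuler}), with
$\|(\rho-\rho_{*},V,S-S_{*})\|_{H^{s}}\leq\delta_{1}$ for all $t\geq0,$ and let
$$\eta=\sup_{t\geq0}\big(\|\nabla S\|_{H^{s-1}}+\|\curl V\|_{H^{s-1}}\big).$$
Then, with $\bar\rho$ and $\bar V(t)$ denoting the spatial means,
$$\sup_{t\geq0}\|(\rho-\bar\rho,V-\bar V(t))\|_{L^{2}}\leq C\eta^{s/(s+2d+2)}.$$
\end{cor}

\noindent{\bf Proof:} The numbers $\bar\rho$ and $\bar S=\bar\rho^{-1}\int\rho S\,dx$ are constant in
time. We normalize so that $\bar\rho=1,$ $\bar S=0,$ and $p_{\rho}(1,0)=1.$ At each time $S$ vanishes
somewhere, so $\|S\|_{H^{s}}\leq C\eta.$ We also pass to the frame moving with velocity $\bar V(t).$
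This makes the mean velocity zero, and it adds to the velocity equation a term $F(t)$ which is
independent of $x.$

Define $\varrho$ by $p(\varrho,0)=p(\rho,S),$ so that $\varrho=\rho+O(|S|).$ Since $S$ is constant
along particle paths, we have
\begin{align*}
(\partial_{t}+V\cdot\nabla)\varrho+A_{1}(\varrho,S)\dv V&=0,\\
(\partial_{t}+V\cdot\nabla)V+A_{2}(\varrho,S)\nabla\varrho&=F(t).
\end{align*}
Here $A_{1}$ and $A_{2}$ are smooth, with $A_{1}(\varrho,0)=\varrho$ and
$A_{2}(\varrho,0)=h'(\varrho),$ where $h$ is the enthalpy for $p(\cdot,0).$ Write
$$\varrho=1+\bar r(t)+r,\qquad V=v+w,$$
where $u=(r,v)$ is admissible and $w$ has zero divergence and zero mean. Then $\chi=(S,\bar r,w)$
satisfies $\|\chi\|_{H^{s}}\leq C\eta.$

Let $E_{j}=A_{j}(\varrho,S)-A_{j}(1+r,0).$ We apply to the equations the orthogonal projection onto
admissible pairs, which annihilates $\partial_{t}\bar r,$ $\partial_{t}w,$ and $F.$ We find that $u$
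solves (\ref{system}) with $P$ and $Q$ as in (\ref{eulerPQ}), and with $f$ equal to the projection of
$$-\big(w\cdot\nabla r+E_{1}\dv v,\ \ w\cdot\nabla v+(v+w)\cdot\nabla w+E_{2}\nabla r\big).$$
The projection acts orthogonally on each Fourier coefficient, so it does not increase
$[\,\cdot\,]_{N}.$ Each $E_{j}$ is a combination of $S$ and $\bar r$ whose coefficients are smooth
functions of $(r,\bar r,S).$ By (\ref{bracket}) and (\ref{moser}), whenever $\|u\|_{(N)}$ and
$\|\chi\|_{(N)}$ are small,
\begin{equation}\label{fullForce}
[f]_{N}\leq CN\|\chi\|_{(N)}\big(\|u\|_{(N)}+\|\chi\|_{(N)}\big).
\end{equation}

Suppose that $u$ is not identically zero. For small $\delta_{1},$ we may take $z$ and $N$ from Theorem
\ref{generalTheorem}(b), with $M=C\delta_{1}.$ If we had $\|\chi\|_{(N)}\leq czN^{-d-2}$ at all times,
with $c$ small, then (\ref{fullForce}) and (\ref{sizeBounds}) would give
$[f]_{N}\leq CcN^{-1}z^{2},$ contrary to (\ref{largeForce}). Hence
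$$czN^{-d-2}\leq\sup_{t\geq0}\|\chi\|_{(N)}\leq CN^{d/2}\eta.$$
Now (\ref{sizeBounds}) yields two bounds, valid at all times:
$$\|u\|_{L^{2}}\leq C_{0}zN^{d/2}\leq CN^{2d+2}\eta,\qquad
\|u\|_{L^{2}}\leq C_{0}zN^{d/2}=C_{0}MN^{-s}.$$
Eliminating $N,$ we obtain $\|u\|_{L^{2}}\leq C\eta^{s/(s+2d+2)},$ which of course also holds if
$u=0.$ Finally, $(\rho-1,V)$ differs from $u$ by at most $C\eta$ in $L^{2},$ and $\eta$ is bounded.
\hfill$\blacksquare$

\section{Discussion}\label{section:discussion}

We have shown that in a homogeneous, irrotational gas on a flat torus, the interactions between weak,
smooth sound waves can never offset their steepening. The conclusion holds for all data, because the
proof does not fix a profile in advance. It selects the largest Fourier mode, and it uses the ratio of
a strong norm to a weak norm to control the small divisors which that mode encounters.

Several questions remain. The most important is whether every nonconstant solution with small, smooth
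data actually forms a shock. Theorem \ref{growthTheorem} ends where the normal form ceases to be a
small correction. To go further, one would have to follow several waves which steepen at the same time
and cross each other repeatedly. We also do not claim that the index $6+5d/2$ is optimal, and we do
not know whether Corollary \ref{eulerCor} holds for all $s>d/2+1.$

For cubic nonlinearities, the square torus is outside the scope of Lemma \ref{cubicLemma}. When
$\Lambda^{*}=\mathbb{Z}^{2},$ the identity
$$(1,1,0)=(1,0,1)+(1,0,-1)+(-1,1,0)$$
is a nontrivial interaction with $\Omega=0.$ Waves in different directions are then coupled at the
same order as they steepen. It would be interesting to know whether such exact resonances can sustain
a small, smooth vibration of a square membrane.

\end{document}
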